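\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\proof}{{\noindent\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{prob}{Problem}
\newcommand{\rD}{r_{\rm D}}
\newcommand{\cdf}{\chi_{{\rm dir},f}}
\newcommand{\clay}{\chi_{\rm lay}}

\title{The Dilworth rate far below the fractional dichromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simonyi and T\'oth bounded the Dilworth rate of a digraph from above by its
fractional dichromatic number. We give an upper bound that is never worse and
can be better by the largest conceivable power of the number $n$ of vertices.
There are undirected graphs, and also oriented ones, for which the new bound is
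$n^{o(1)}$ while the old one is $n^{1-o(1)}$, even when applied to blocks of
any length fixed in advance. The largest gap known before was quadratic.

The same graphs have independence number $n^{o(1)}$ and Shannon capacity
$n^{1-o(1)}$. This answers a question of Alon and Orlitsky, and its
generalization by Alon and Lubetzky, in the negative.
\end{abstract}

\section{Introduction}

Alice has sent Bob a long text over an unreliable channel. Both of them know
which letters can turn into which others. She now pays for a reliable channel
to send a checksum, from which Bob must be able to tell with certainty whether
his copy is intact. Simonyi and T\'oth \cite{ST} introduced the Dilworth rate
to measure how short the checksum can be, and they gave a recipe for designing
one from the acyclic sets of the digraph of possible mistakes.

Suppose that Alice follows the recipe and gets a checksum almost as long as
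the text. She tries again with pairs of letters, then with triples, and so on
up to blocks of a hundred, always with the same result. May she conclude that
no short checksum exists? We show that she may not. A checksum of one percent
of the length of the text can still be enough.

\medskip
Section~\ref{sec:def} recalls the definitions and the bound of \cite{ST}. It
also describes the largest saving over that bound that we could find in the
literature, a factor of $2-o(1)$ in the length of the checksum, which goes back
to Alon and Orlitsky \cite{AO}.

Section~\ref{sec:bound} contains the new upper bound and the statement of our
main result, Theorem~\ref{thm:main}, by which the saving can be an arbitrarily
large factor.

The proof takes two steps. In Section~\ref{sec:sum} we construct any number of
graphs that have only small independent sets and yet can share a one-letter
checksum. In Section~\ref{sec:pow} we pass to random samples of these graphs
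in order to control their powers and orientations.

Section~\ref{sec:cap} gives the consequences for Shannon capacity, and
Section~\ref{sec:open} lists some questions that remain.

We write $\log$ for the binary logarithm, $h$ for the binary entropy function
and $[m]$ for $\{1,\dots,m\}$.

\section{The Dilworth rate and its known bounds}\label{sec:def}

Digraphs are finite and loopless. An undirected graph is identified with the
digraph containing each of its edges in both directions. The chromatic number
$\chi$ and the independence number $\alpha$ of a digraph are those of the
underlying undirected graph.

\begin{defi}
The {\em AND product} $\vec G_1\wedge\dots\wedge\vec G_k$ has vertex set
$\prod_iV(\vec G_i)$. It has an edge from $x$ to $y\ne x$ if
$(x_i,y_i)\in E(\vec G_i)$ for every $i$ with $x_i\ne y_i$. Writing
$\vec G^{\wedge t}$ for the $t$-th power, put
$$\rD(\vec G)=\lim_{t\to\infty}\chi(\vec G^{\wedge t})^{1/t},\qquad
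\Theta(\vec G)=\lim_{t\to\infty}\alpha(\vec G^{\wedge t})^{1/t}.$$
The first quantity is the (non-logarithmic) {\em Dilworth rate}.
\end{defi}

Alice needs $\log\rD(\vec G)$ bits of checksum per letter \cite{ST}. For an
undirected graph this is the Witsenhausen rate \cite{W}, and $\Theta$ is the
Shannon capacity. In general $\log\Theta(\vec G)$ is the Sperner capacity of
the complement of $\vec G$. The definitions give
$\rD(\vec G^{\wedge s})=\rD(\vec G)^s$ and
$\Theta(\vec G^{\wedge s})=\Theta(\vec G)^s$, and $\chi\alpha\ge|V|$ gives
\begin{equation}\label{eq:lower}
\rD(\vec G)\,\Theta(\vec G)\ge|V(\vec G)|.
\end{equation}

\begin{defi}
A set of vertices is {\em acyclic} if it spans no directed cycle, cycles of
length $2$ included. The largest size of such a set is $a(\vec G)$. The
{\em fractional dichromatic number} $\cdf(\vec G)$ is the least total weight of
a nonnegative weighting of the acyclic sets in which the sets through any
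vertex weigh at least $1$ together.
\end{defi}

Summing these constraints, and noting that independent sets are acyclic, we get
\begin{equation}\label{eq:triv}
|V(\vec G)|/a(\vec G)\le\cdf(\vec G)\le\chi(\vec G).
\end{equation}

\begin{thm}[Simonyi and T\'oth \cite{ST}]\label{thm:ST}
Every digraph satisfies $\rD(\vec G)\le\cdf(\vec G)$.
\end{thm}

Applied to blocks of length $t$, the theorem gives
$\rD(\vec G)\le\cdf(\vec G^{\wedge t})^{1/t}$. By (\ref{eq:triv}) these bounds
converge to $\rD(\vec G)$.

Theorem~\ref{thm:ST} is not always tight. The self-complementary Ramsey Cayley
graphs of Alon and Orlitsky \cite{AO} have $n$ vertices, $\cdf=n^{1-o(1)}$ and
$\rD=n^{1/2+o(1)}$. We know of no earlier example in which $\cdf$ exceeds
$\rD^2$.

\begin{rem}\label{rem:tour}
{\rm The same method works for tournaments (cf.\ Alon \cite{A}) and so answers
Problem~2 of \cite{ST}, which asks whether a tournament can have $\rD<\cdf$.
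For an odd prime $p$, form $S$ by choosing one element at random from each pair
$\{s,-s\}\subseteq\mathbb Z_p\setminus\{0\}$. Let $\vec T$ have the edges
$(x,x+s)$, $s\in S$. Then $(x,y)\mapsto x+y$ properly colors
$\vec T^{\wedge2}$, so $\rD(\vec T)\le\sqrt p$. From any $w^3$ residues one can
greedily select $w$ with all differences distinct. A sequence of $w$ such
residues is transitively ordered with probability $2^{-\binom w2}$. A union
bound with $w=\lceil2\log p\rceil+2$ gives a choice of $S$ with
$a(\vec T)<w^3$, and thus $\cdf(\vec T)=p^{1-o(1)}$.} $\Diamond$
\end{rem}

\section{A stronger upper bound}\label{sec:bound}

\subsection{Lexicographic products}

\begin{defi}
The {\em lexicographic product} $\vec G_1\circ\dots\circ\vec G_k$ has vertex
set $\prod_iV(\vec G_i)$. It has an edge from $x$ to $y\ne x$ if
$(x_i,y_i)\in E(\vec G_i)$ for the {\em first} $i$ with $x_i\ne y_i$. We call
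$x_i$ the $i$-th {\em layer} of $x$.
\end{defi}

This product contains the AND product as a spanning subgraph. In the long run
its additional edges cost nothing.

\begin{prop}\label{prop:lex}
If $\vec L=\vec G_1\circ\dots\circ\vec G_k$ and
$\vec F=\vec G_1\wedge\dots\wedge\vec G_k$, then
$$\rD(\vec L)=\rD(\vec F)\qquad\mbox{and}\qquad\Theta(\vec L)=\Theta(\vec F).$$
\end{prop}

\proof
Only $\rD(\vec L)\le\rD(\vec F)$ and $\Theta(\vec L)\ge\Theta(\vec F)$ need
proof. Let $V$ be the common vertex set. For $x\in V^t$ write $x_{j,i}$ for the
$i$-th layer of the $j$-th letter. We define $\Phi(x)\in V^{t+k-1}$ by delaying
layer $i$ by $i-1$ places:
$$\Phi(x)_{j+i-1,\,i}=x_{j,i}.$$
The $k-1$ empty places in each layer are filled with a padding that does not
depend on $x$.

Let $(x,y)$ be an edge of $\vec L^{\wedge t}$, and let $p$ be the first place
with $\Phi(x)_p\ne\Phi(y)_p$. Suppose that these letters differ in layer $i$,
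and put $j=p-i+1$. The earlier layers of $x_j$ and $y_j$ were moved to places
before $p$, so they agree. Hence $(x_{j,i},y_{j,i})\in E(\vec G_i)$. This shows
that $(\Phi(x)_p,\Phi(y)_p)$ is an edge of $\vec F$.

Coloring each letter of $\Phi(x)$ by a proper coloring of $\vec F$ therefore
gives $\chi(\vec L^{\wedge t})\le\chi(\vec F)^{t+k-1}$. Likewise, if $I$ is
independent in $\vec F$, then $\Phi^{-1}(I^{t+k-1})$ is independent in
$\vec L^{\wedge t}$. For the best of the $|V|^{k-1}$ paddings this set has at
least $|I|^{t+k-1}/|V|^{k-1}$ elements. Thus
\begin{equation}\label{eq:one}
\rD(\vec L)\le\chi(\vec F),\qquad\Theta(\vec L)\ge\alpha(\vec F).
\end{equation}
After regrouping coordinates, $\vec L^{\wedge s}$ is a spanning subgraph of
$\vec G_1^{\wedge s}\circ\dots\circ\vec G_k^{\wedge s}$. Applying
(\ref{eq:one}) to the latter product, we get
$\rD(\vec L)^s\le\chi(\vec F^{\wedge s})$ and
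$\Theta(\vec L)^s\ge\alpha(\vec F^{\wedge s})$. Now let $s\to\infty$.
\qed

\begin{rem}
{\rm Staggering the layers is a familiar device from block Markov coding. For
undirected graphs, Sason \cite{Sas} notes $\Theta(L)\le\Theta(F)$ and poses a
problem on the relation between the two capacities. Related identities for the
asymptotic spectrum of graphs are due to Vrana \cite{V}.} $\Diamond$
\end{rem}

\subsection{The layered dichromatic number}

\begin{defi}
The {\em layered dichromatic number} $\clay(\vec G)$ is the infimum of
$\cdf(\vec G_1\wedge\dots\wedge\vec G_k)$ over all $k\ge1$ and all digraphs
$\vec G_1,\dots,\vec G_k$ such that $\vec G$ is isomorphic to a subgraph of
$\vec G_1\circ\dots\circ\vec G_k$.
\end{defi}

\begin{thm}\label{thm:lay}
Every digraph satisfies
$$\rD(\vec G)\le\clay(\vec G)\le\cdf(\vec G).$$
\end{thm}

\proof
The Dilworth rate does not increase when we pass to a subgraph. So the first
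inequality follows from Proposition~\ref{prop:lex} and Theorem~\ref{thm:ST}.
For the second one take $k=1$.
\qed

The substance of the improvement is in the size of the second gap. On $n$
vertices all three parameters lie between $1$ and $n$, so the exponents in the
next theorem are best possible.

\begin{thm}\label{thm:main}
Let $0<\varepsilon<1$ and let $u$ be a positive integer. For infinitely many
$n$ there are an undirected graph $G$ on $n$ vertices and an orientation
$\vec G$ of it such that both $\vec F=G$ and $\vec F=\vec G$ satisfy
$$\rD(\vec F)\le\clay(\vec F)\le n^{\varepsilon},$$
while for every $1\le t\le u$
$$a(\vec F^{\wedge t})\le n^{\varepsilon}\qquad\mbox{and}\qquad
\cdf(\vec F^{\wedge t})^{1/t}\ge n^{1-\varepsilon}.$$
\end{thm}

In particular, no polynomial of $\rD$ is an upper bound on $\cdf$. The proof is
completed at the end of Section~\ref{sec:pow}.

\section{Many graphs with a common checksum}\label{sec:sum}

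From now on $Z=\mathbb F_2^d$, $N=2^d$ and $m=32d$. A set
$S\subseteq Z\setminus\{0\}$ defines the Cayley graph in which $x$ and $y$ are
adjacent if $x+y\in S$. We need a robust way of saying that this graph has no
independent set of size $N^\delta$.

\begin{defi}
Let $0<\delta<1$. A set $S\subseteq Z$ is {\em $\delta$-rich} if there are at
most $N^\delta$ families of nonempty subsets of $Z$ with the following
properties.
\begin{itemize}
\item[(R1)] Every $A\subseteq Z$ with $|A|\ge N^\delta$ contains a member of
one of the families.
\item[(R2)] If $B$ and $B'$ (possibly equal) are in the same family, and
$x\in B$, $y\in B'$ are uniform and independent, then
$\Pr(x+y\in S)\ge1-\delta$.
\end{itemize}
\end{defi}

\begin{prop}\label{prop:sets}
Fix $k\ge1$ and $0<\delta<1$, and let $d$ be a sufficiently large power of $2$.
There are $\delta$-rich sets $S_1,\dots,S_k\subseteq Z$ such that
\begin{equation}\label{eq:sum}
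\sum_{i\in J}s_i\ne0\quad\mbox{whenever }\emptyset\ne J\subseteq[k]
\mbox{ and }s_i\in S_i\mbox{ for }i\in J.
\end{equation}
\end{prop}

By (\ref{eq:sum}), the single letter $x_1+\dots+x_k$ is a checksum for all $k$
Cayley graphs at once.

The idea of the construction is as follows. We certify that a partial sum is
nonzero by a linear functional that does not vanish on it, together with some
further functionals, its guards, that do vanish. The next summand is given two
options. It may leave the certificate alone, or it may switch on one of the
guards, which then takes over as the certificate with fewer guards of its own.
Expansion will allow a few functionals to provide the second option for almost
all certificates. This use of guards was suggested by the construction of
Balodis, Ben-David, G\"o\"os, Jain and Kothari \cite{BBGJK} in certificate
complexity.

\subsection{Two lemmas}

The first lemma is the standard random construction of an expander.

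\begin{lem}\label{lem:exp}
Let $q=\rho m$ be an integer, $0<\rho<1$, and let $\ell\ge1+2/\rho^2$ be an
integer. There are sets $U(c)\subseteq[m]$, $c\in[m]$, such that
\begin{itemize}
\item[(i)] $c\in U(c)$, $|U(c)|\le\ell$, and each index lies in at most $\ell$
of the sets;
\item[(ii)] if $|Q|=q$, then $\bigcup_{c\in Q}U(c)$ misses fewer than $q$
indices.
\end{itemize}
\end{lem}

\proof
Let $U(c)$ consist of $c$ and its images under $\ell-1$ independent random
permutations. Then (i) holds. A random permutation maps a given $q$-set
outside another given $q$-set with probability at most $(1-\rho)^q$. So (ii)
fails with probability at most $4^m\exp(-\rho^2m(\ell-1))<1$.
\qed

The second lemma provides functionals that cannot be predicted from their
guards on any large set. Its proof uses the linear independence argument of
Zyablov and Pinsker \cite{ZP} from list decoding.

\begin{lem}\label{lem:ent}
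Let $g_1,\dots,g_m$ map $Z$ into a set of $\nu$ elements. There are linear
functionals $f_1,\dots,f_m:Z\to\mathbb F_2$ such that, whenever $X$ is uniform
on a subset of $Z$ of size at least $2^{32\nu+2}$,
$$\frac1m\sum_{c=1}^mH\bigl(f_c(X)\mid g_c(X)\bigr)\ge\frac12.$$
\end{lem}

\proof
Put $p=32\nu$ and choose the $f_c$ uniformly and independently. Fix linearly
independent vectors $x_1,\dots,x_p$, and fix maps $\psi_1,\dots,\psi_m$ from
the $\nu$-element set to $\mathbb F_2$. The $mp$ bits
$f_c(x_j)+\psi_c(g_c(x_j))$ are uniform and independent. By Hoeffding's
inequality, the probability that fewer than a third of them equal $1$ is at
most $\exp(-mp/18)$. The vectors and maps can be chosen in at most
$2^{dp+m\nu}=2^{mp/16}$ ways, and $(\ln2)/16<1/18$. So we can fix the $f_c$ in
such a way that at least a third of the bits equal $1$ for every choice.

Now $p$ independent copies of $X$ are linearly dependent with probability at
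most $(1+2+\dots+2^{p-1})/2^{p+2}<1/4$. Taking expectations, we obtain
$$\frac1m\sum_c\Pr\bigl(f_c(X)\ne\psi_c(g_c(X))\bigr)\ge\frac34\cdot\frac13
=\frac14$$
for all maps $\psi_c$. Let $\psi_c$ give the more likely value of $f_c(X)$
given $g_c(X)$, and use $h(z)\ge2z$ for $0\le z\le1/2$.
\qed

\subsection{The construction}

Let $b$ be a power of $2$. Put $D_k=1$, and for $i=k,\dots,1$ put
$$\ell_i=b^7D_i^4,\qquad D_{i-1}=\ell_iD_i.$$
Further, let
$$\zeta=\frac1{2^k\ell_1\cdots\ell_k},\qquad\eta=\delta\zeta.$$
The product $\ell_1\cdots\ell_k$ is a power of $b$ whose exponent depends only
on $k$. We can therefore fix $b$ so large that
\begin{equation}\label{eq:b}
32\Bigl(2h(1/b)+\frac{3k}b\Bigr)\le\frac\delta2
\qquad\mbox{and}\qquad\log\frac1\eta\le\frac b2.
\end{equation}
In particular $b\ge192k$. None of these constants depends on $d$. As $d$ is a
large power of $2$, the numbers
$$\kappa_i=\frac m{bD_i},\qquad q_i=\frac m{b^3D_i^2}$$
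are integers. For $i\in[k]$ let $U_i(c)$ be the sets given by
Lemma~\ref{lem:exp} with $q=q_i$ and $\ell=\ell_i$. Define
$$P_k(c)=\{c\},\qquad P_{i-1}(c)=\bigcup_{e\in U_i(c)}P_i(e).$$
Then $c\in P_i(c)$ and $|P_i(c)|\le D_i$.

We choose linear functionals $f_{i,c}$, $c\in[m]$, for $i=k,k-1,\dots,1$ in
this order. When level $i$ is reached, the linear maps
$$g_{i,c}(x)=\bigl(f_{j,e}(x):\ i<j\le k,\ e\in P_i(c)\bigr)$$
are already defined. (For $i=k$ they are zero maps.) Their coordinates are the
guards, and there are at most $(k-1)D_i$ of them. Let $f_{i,1},\dots,f_{i,m}$
be the functionals that Lemma~\ref{lem:ent} gives for
$g_{i,1},\dots,g_{i,m}$, with $\nu=2^{kD_i}$. Finally put
$$\varphi_c(x)=(f_{1,c}(x),\dots,f_{k,c}(x)).$$
For $i\ge2$ the definition of $P_{i-1}(c)$ shows that
\begin{equation}\label{eq:guard}
g_{i-1,c}(x)=0\ \Longrightarrow\ f_{i,e}(x)=0\mbox{ and }g_{i,e}(x)=0
\mbox{ for all }e\in U_i(c).
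\end{equation}

\begin{defi}
Given $s\in Z$ and a level $i$, call an index $c\in[m]$
\begin{itemize}
\item {\em active} if $f_{i,c}(s)=1$ and $g_{i,c}(s)=0$;
\item {\em covered} if $U_i(c)$ contains an active index;
\item {\em quiet} if $\varphi_c(s)=0$ and $g_{i,c}(s)=0$.
\end{itemize}
The set $S_i$ consists of those $s$ for which, at level $i$, at least $m/2$
indices are covered and at most $\zeta m$ are neither covered nor quiet.
\end{defi}

The next two lemmas together prove Proposition~\ref{prop:sets}.

\subsection{Absence of zero sums}

\begin{lem}
The sets $S_1,\dots,S_k$ satisfy (\ref{eq:sum}).
\end{lem}

\proof
Given $J$ and the vectors $s_j$, put
$$\sigma_i=\sum_{j\in J,\ j\le i}s_j,\qquad
W_i=\{c:\varphi_c(\sigma_i)\ne0,\ g_{i,c}(\sigma_i)=0\}.$$
Let $\theta_i=m/(2^i\ell_1\cdots\ell_i)$. We show by induction that
$|W_i|\ge\theta_i$ for $\min J\le i\le k$. Then $W_k\ne\emptyset$, so
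$\sigma_k\ne0$.

If $i=\min J$, then $W_i$ contains all indices active for $s_i$. Each of them
covers at most $\ell_i$ indices, so there are at least
$m/(2\ell_i)\ge\theta_i$ of them.

Let $i>\min J$. If $i\notin J$, then $W_{i-1}\subseteq W_i$ by
(\ref{eq:guard}) with $e=c$. Suppose that $i\in J$, take $c\in W_{i-1}$, and
consider its status for $s_i$ at level $i$. If $c$ is quiet, then $c\in W_i$,
again by (\ref{eq:guard}). If $c$ is covered by an active $e\in U_i(c)$, then
(\ref{eq:guard}) applied to $\sigma_{i-1}$ gives
$$f_{i,e}(\sigma_i)=0+1,\qquad g_{i,e}(\sigma_i)=0+0,$$
so $e\in W_i$. In both cases $U_i(c)$ meets $W_i$. Since
$\zeta m=\theta_k\le\theta_{i-1}/2$, one of these cases occurs for at least
$\theta_{i-1}/2$ indices $c$. Hence
$|W_i|\ge\theta_{i-1}/(2\ell_i)=\theta_i$.
\qed

\subsection{Richness}

In the following proof we fix popular values until none is left, as in the
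decomposition into blockwise dense sources in \cite{GLMWZ}.

\begin{lem}
Each $S_i$ is $\delta$-rich.
\end{lem}

\proof
Fix $i$ and drop it from the notation $D_i$, $\kappa_i$, $q_i$, $U_i$,
$f_{i,c}$ and $g_{i,c}$. For $K\subseteq[m]$ write $f_K=(f_e)_{e\in K}$.

A {\em label} consists of sets $K,Q\subseteq[m]$ with $|K|\le\kappa$ and
$|Q|<q$, a value for each $g_e$ with $e\in K$, and a value for each
$(\varphi_c,g_c)$ with $c\in Q$. The family of this label consists of the
nonempty sets $B\subseteq Z$ on which these maps take the prescribed values and
which satisfy the following condition.
\begin{itemize}
\item[$(*)$] For every $c\notin Q$, the map $f_{K\cap U(c)}$ takes each value
on fewer than $\eta|B|$ points of $B$.
\end{itemize}
Both $K$ and $Q$ have at most $m/b$ elements, and the values take up at most
$kD\kappa+2kDq\le3km/b$ bits. By (\ref{eq:b}) the number of labels is at most
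$2^{(2h(1/b)+3k/b)m}\le N^{\delta}$.

\smallskip
We first check (R2). Let $B,B'$ have the same label, let $x\in B$ and $y\in B'$
be uniform and independent, and put $s=x+y$. Every $c\in Q$ is quiet for $s$.
If $c\notin Q$, then by $(*)$, with probability at least $1-\eta$, some
$e\in K\cap U(c)$ has $f_e(s)=1$. As $g_e(s)=0$, this $e$ is active and $c$ is
covered. By Markov's inequality, with probability at least
$1-\eta/\zeta=1-\delta$ all but at most $\zeta m$ indices outside $Q$ are
covered. Since $q+\zeta m\le m/2$, we then have $s\in S_i$.

\smallskip
For (R1) let $|A|\ge N^\delta$, and let $X$ be uniform on $A$. Given indices
$c_1,\dots,c_\kappa$, put $\xi_j=f_{c_j}(X)$ and $Y_j=g_{c_j}(X)$. The chain
rule gives
\begin{equation}\label{eq:chain}
H(\xi_1,\dots,\xi_\kappa\mid Y_1,\dots,Y_\kappa)\ge
\sum_{j=1}^\kappa H\bigl(\xi_j\mid Y_j,\,(\xi_{j'},Y_{j'})_{j'\ne j}\bigr).
\end{equation}
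Fix $j$ and all the indices except $c_j$. The variables
$(\xi_{j'},Y_{j'})_{j'\ne j}$ split $A$ into at most
$2^{kD\kappa}\le N^{\delta/2}$ parts. The size threshold in
Lemma~\ref{lem:ent} does not depend on $d$, so for large $d$ at least half of
$A$ lies in parts that reach it. Applying that lemma in each such part, we see
that the average over $c_j$ of the $j$-th term in (\ref{eq:chain}) is at least
$1/4$.

Consequently the left side of (\ref{eq:chain}) is at least $\kappa/4$ for some
choice of the indices. Let $K$ be the set of these indices. On some fiber of
$(g_e)_{e\in K}$ in $A$, the map $f_K$ takes at least $2^{\kappa/4}$ values.
Keeping one point for each value, we get a set $B\subseteq A$ with
$|B|\ge2^{\kappa/4}$ on which $f_K$ is injective and each $g_e$, $e\in K$, is
constant.

Start with $Q=\emptyset$ and repeat the following step while $(*)$ fails. Take
an index $c\notin Q$ violating it. Restrict $B$ to the most frequent value of
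$f_{K\cap U(c)}$, then to the most frequent value of $(\varphi_c,g_c)$, and add
$c$ to $Q$. One step decreases $\log|B|$ by at most
$\log(1/\eta)+2kD\le bD$. If $q$ steps were made, we would have
$$\log|B|\ge\frac\kappa4-qbD=\frac\kappa4-\frac\kappa b>\frac\kappa b\ge q.$$
But by Lemma~\ref{lem:exp}(ii), fewer than $q$ coordinates of the injective map
$f_K$ would then be nonconstant on $B$, giving $\log|B|<q$. So the process
stops with $|Q|<q$, and the final $B$ belongs to one of our families.
\qed

\begin{rem}
{\rm This already proves Theorem~\ref{thm:main} for undirected graphs and
$u=1$, even with a Cayley graph. The lexicographic product of the Cayley graphs
of $S_1,\dots,S_k$ has $n=N^k$ vertices. Its independence number, the product
of those of the factors, is below $n^\delta$, while $\clay\le n^{1/k}$ by
(\ref{eq:sum}).} $\Diamond$
\end{rem}

\section{Fixed powers and orientations}\label{sec:pow}

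Given $\varepsilon$ and $u$ as in Theorem~\ref{thm:main}, put
$$k=\lceil11u/\varepsilon\rceil,\qquad\delta=\varepsilon/(77u^3),$$
and take $S_1,\dots,S_k$ from Proposition~\ref{prop:sets}. Throughout this
section $N$ is sufficiently large in terms of $\varepsilon$ and $u$.

\subsection{Edges in several coordinates at once}

Let $1\le v\le u$ and let $i_1,\dots,i_v\in[k]$, repetitions allowed. In the
next two lemmas ${\cal G}$ is the graph on $Z^v$ in which $x$ and $y$ are
adjacent if $x_j+y_j\in S_{i_j}$ for {\em every} $j$.

\begin{lem}\label{lem:deg}
Every $A\subseteq Z^v$ with $|A|\ge N^{v-1/2}$ contains a vertex that has at
least $N^{-2u\delta}|A|$ neighbors in $A$.
\end{lem}

\proof
Put $\Lambda=N^\delta$, so that $2(2\Lambda)^u\le N^{2u\delta}\le N^{1/2}$. We
define weight functions $1_A=\omega_0\ge\omega_1\ge\dots\ge\omega_v\ge0$ on
$Z^v$ whose total weights satisfy
$\omega_j(A)\ge\omega_{j-1}(A)/(2\Lambda)$.

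Suppose that $\omega_{j-1}$ is given. For $z\in Z^{v-j}$ and $x\in Z$ let
$$\mu_z(x)=\sum_{y\in Z^{j-1}}\omega_{j-1}(y,x,z)\le N^{j-1}.$$
We decompose each $\mu_z$ greedily. While the support of what remains has at
least $\Lambda$ points, it contains a member $B$ of one of the families of
$S_{i_j}$. We subtract the largest multiple of $1_B$ that keeps the remainder
nonnegative, which makes the support smaller. The final remainders, summed over
all $z$, weigh at most
$$\Lambda N^{v-1}\le\tfrac12N^{v-1/2}(2\Lambda)^{-(u-1)}
\le\tfrac12\omega_{j-1}(A).$$
So the pieces coming from some single family ${\cal B}_j$ weigh at least
$\omega_{j-1}(A)/(2\Lambda)$ altogether. Let $\mu'_z\le\mu_z$ be the sum of
these pieces of $\mu_z$, and put
$$\omega_j(y,x,z)=\omega_{j-1}(y,x,z)\,\mu'_z(x)/\mu_z(x),$$
where $0/0=0$.

The steps after the $j$-th multiply the weights by factors that depend only on
the coordinates $j+1,\dots,v$. Hence the $j$-th marginal of $\omega_v$ is a
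nonnegative combination of the functions $\mu'_z$, and thus of uniform
distributions on members of ${\cal B}_j$. By (R2) and a union bound, two
independent points with distribution $\omega_v/\omega_v(A)$ are adjacent with
probability at least $1-v\delta\ge1/2$. So the neighbors of some point of $A$
weigh at least $\omega_v(A)/2\ge N^{-2u\delta}|A|$. As $\omega_v\le1_A$, this
proves the lemma.
\qed

\begin{lem}\label{lem:KW}
Let $w=\lceil2N^{3u\delta}\rceil$. The probability that $w$ independent uniform
points of $Z^v$ span no edge of ${\cal G}$ is at most $N^{-w/5}$.
\end{lem}

\proof
We use the algorithm of Kleitman and Winston \cite{KW}. Given an independent
set $I$, start with $A=Z^v$ and $T=\emptyset$. While $|A|\ge N^{v-1/2}$, take a
vertex $x$ of maximum degree in ${\cal G}[A]$, breaking ties by a fixed order.
If $x\notin I$, delete it from $A$. If $x\in I$, put it into $T$ and delete it
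from $A$ together with its neighbors. At the end $T\subseteq I\subseteq T\cup A$,
and by Lemma~\ref{lem:deg}
$$|T|\le1+N^{2u\delta}\ln N\le w/2.$$
The run can be reproduced from $T$ alone. So $T$ determines the set $T\cup A$,
which has at most $2N^{v-1/2}$ elements.

If the random points span no edge, then at most $w/2$ of them therefore
determine a set of density at most $2N^{-1/2}$ that contains all the others.
This has probability at most $2^w(2N^{-1/2})^{w/2}\le N^{-w/5}$.
\qed

\subsection{Sampling and orienting}

Let $V_1,\dots,V_k$ be disjoint sets of size $M=\lfloor N^{1/(10u)}\rfloor$. A
map $\lambda:\bigcup_iV_i\to Z$ defines graphs $G_i$ on the sets $V_i$, where
$x$ and $y$ are adjacent if $\lambda(x)+\lambda(y)\in S_i$.

An {\em array} is a matrix with at least one and at most $u$ columns, all
entries distinct, and each column contained in one of the sets $V_i$. Two rows
are {\em joined} if their entries are adjacent in every column. Given
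orientations $\vec G_i$ of the graphs, a row {\em points to} another if in
every column its entry sends an edge to the entry of the other.

\begin{lem}\label{lem:array}
The map $\lambda$ and the orientations can be chosen so that in every array
with $w^2$ rows the relation of pointing contains a directed cycle.
\end{lem}

\proof
There are at most $u(kM)^{up}$ arrays with $p$ rows. Choose the values of
$\lambda$ uniformly and independently. By Lemma~\ref{lem:KW}, the expected
number of arrays with $w$ rows, no two of them joined, is at most
$$u(kM)^{uw}N^{-w/5}\le u\,(k^uN^{-1/10})^w<1.$$
Fix $\lambda$ so that there is no such array. By Tur\'an's theorem, every array
with $w^2$ rows then has at least $(w^3-w^2)/2\ge w^3/4$ joined pairs of rows.

Now orient all edges uniformly and independently. In a joined pair, the later
row points to the earlier one with probability at least $2^{-u}$. Within an
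array these events are independent, since the entries are distinct. So the
expected number of arrays with $w^2$ rows in which no row points to an earlier
one is at most
$$u(kM)^{uw^2}\exp(-2^{-u}w^3/4)<1,$$
where we used that $w/\log N\to\infty$. Fix orientations with no such array.
Any array with $w^2$ rows and no directed cycle could be turned into one by
reordering its rows.
\qed

The last step of the following proof, which makes the entries distinct, is
similar to one used by Alon and Lubetzky \cite{AL}.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:main}.}
Take the graphs given by Lemma~\ref{lem:array} and put
$$G=G_1\circ\dots\circ G_k,\qquad\vec G=\vec G_1\circ\dots\circ\vec G_k.$$
Then $\vec G$ is an orientation of $G$, and $n=M^k\ge N^{k/(11u)}$. By
(\ref{eq:sum}), the map $x\mapsto\lambda(x_1)+\dots+\lambda(x_k)$ properly
colors $G_1\wedge\dots\wedge G_k$. Hence
$$\clay(\vec G)\le\clay(G)\le N\le n^{11u/k}\le n^\varepsilon,$$
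and Theorem~\ref{thm:lay} gives the bounds on the Dilworth rates.

Let $t\le u$ and $p=u^{u+2}w^2$. Suppose that $I$ is an acyclic set in
$\vec G^{\wedge t}$ with $|I|>(tk)!\,p^{tk}$. Regard a word of $I$ as the set
of its $tk$ pairs (position, entry), a position being one layer of one letter.
The sunflower lemma \cite{ER} says that among more than $r!\,(p-1)^r$ sets of
size $r$ there are $p$ whose pairwise intersections all coincide. We thus find
$p$ words in $I$ whose entries in each position are either all equal or all
distinct.

For each of the $t$ letters that is not the same in all these words, take its
first nonconstant layer. This gives a matrix with $p$ rows and between $1$ and
$u$ columns. Each column lies in one $V_i$ and has distinct entries. If a row
points to another, then the corresponding words form an edge of
$\vec G^{\wedge t}$.

At least $p/u^u$ rows have the same pattern of equalities among their entries.
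Keep these rows, and keep one column from each class of identical columns. This
does not change which of the kept rows point to which, and now the entries
within each row are distinct. A row shares an entry with at most $u^2$ rows,
itself included. So we can greedily select $p/u^{u+2}=w^2$ rows that form an
array. Lemma~\ref{lem:array} now gives a directed cycle in $I$, a
contradiction.

Since $\vec G^{\wedge t}$ is a spanning subgraph of $G^{\wedge t}$ and
$ukp\le N^{7u\delta}$, we conclude that
$$a(G^{\wedge t})\le a(\vec G^{\wedge t})\le(ukp)^{uk}\le N^{7u^2k\delta}
\le n^{77u^3\delta}=n^\varepsilon.$$
By (\ref{eq:triv}) both powers have fractional dichromatic number at least
$n^{t-\varepsilon}\ge n^{(1-\varepsilon)t}$. Letting $d$ grow gives infinitely
many values of $n$.
\qed

\section{Connections to Shannon capacity}\label{sec:cap}

Alon and Orlitsky \cite{AO} showed that $\Theta(G)/\alpha(G)$ can be as large
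as $n^{1/2-o(1)}$ for a graph on $n$ vertices, and asked whether this is the
largest possible ratio. Alon and Lubetzky \cite{AL} constructed, for each fixed
$u$, graphs whose capacity exceeds
$\max_{t\le u}\alpha(G^{\wedge t})^{1/t}$ by a factor of $n^{1/(u+1)-o(1)}$.
In their concluding section they generalize the question of \cite{AO}, and ask
whether for fixed $u\ge2$ this factor is always at most $n^{1/u+o(1)}$. Both
answers are negative, and the correct exponent is $1$ for every $u$.

\begin{cor}
For every $0<\varepsilon<1$ and every $u$ there are graphs $G$ with an
arbitrarily large number $n$ of vertices such that
$$\Theta(G)\ge n^{1-\varepsilon}\qquad\mbox{and}\qquad
\alpha(G^{\wedge t})\le n^\varepsilon\quad\mbox{for all }t\le u.$$
\end{cor}

\proof
Take the graph $G$ of Theorem~\ref{thm:main} and apply (\ref{eq:lower}). In an
undirected graph the acyclic sets are exactly the independent sets.
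\qed

\section{Open problems}\label{sec:open}

Our upper bound on the Dilworth rate of the graphs in Theorem~\ref{thm:main}
tends to infinity with $n$. So the theorem excludes a polynomial converse to
Theorem~\ref{thm:ST}, but not every converse.

\begin{prob}
Is there a sequence of digraphs with $\rD$ bounded and $\cdf$ unbounded?
\end{prob}

The oriented graphs we constructed are not tournaments, and for tournaments we
only have the quadratic gap of Remark~\ref{rem:tour}.

\begin{prob}
Is there a constant $C$ such that $\cdf(\vec T)\le\rD(\vec T)^C$ for every
tournament $\vec T$?
\end{prob}

Finally, our construction needs very large alphabets. It does not settle
Problem~1 of \cite{ST}, which asks for the Dilworth rate of the complement of
the alternating $5$-cycle.

\end{document}
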